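\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,bm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}
\newcommand{\E}{\mathbb E}\newcommand{\N}{\mathbb N}\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\V}{\mathbf V}
\newcommand{\Pj}{\mathsf P}\newcommand{\cM}{\mathcal M}\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}\newcommand{\eps}{\varepsilon}\newcommand{\bh}{{\bm h}}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator*{\avg}{avg}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}

\title[Multilinear ergodic averages along vector polynomials]
{Pointwise convergence of multilinear ergodic averages along vector polynomials}
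\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(T_a)_{a\in S}$ be finitely many commuting invertible measure-preserving
transformations, and let $(P_a)_{a\in S}$ be integer polynomials in $m$ variables with
linearly independent leading forms. Split $S$ into blocks $S_0,\dots,S_k$ and put
$U_j(n)=\prod_{a\in S_j}T_a^{P_a(n)}$. We prove that the averages
\[
\frac1{N^m}\sum_{n\in\{1,\dots,N\}^m}f_1(U_0(n)U_1(n)x)\cdots f_k(U_0(n)U_k(n)x)
\]
converge almost everywhere. The theorem of Kosz, Mirek, Peluse, Wan and Wright is the
case where $m=1$, $S_0$ is empty and the other blocks are singletons. The new cases
include products of transformations, polynomials in several variables, and some families
of equal degree, such as $f(T^{n^2}x)g(T^{n^2+n}x)$. When $S_0$ is empty we also bound
the $r$-variation over all $N$, for every $r>2$.
\end{abstract}

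\maketitle

\section{Introduction}

\subsection{A brief history}
Write $[N]=\{1,\dots,N\}$ and let $\E$ denote an average. The commutative case of the
Furstenberg--Bergelson--Leibman conjecture \cite{BL} predicts that
\begin{equation}\label{FBL}
\E_{n\in[N]}\prod_{j\in[k]}f_j\big(T_1^{P_{1,j}(n)}\cdots T_D^{P_{D,j}(n)}x\big)
\end{equation}
converges almost everywhere for all commuting invertible measure-preserving
transformations $T_i$ of a probability space, all integer polynomials $P_{i,j}$ and all
bounded $f_j$. Bergelson's question \cite[Question~9]{Be2} is the case where each
function is moved by powers of one transformation. Convergence in $L^2$ is a theorem of
Walsh \cite{W}.

Bourgain proved pointwise convergence for $k=1$ \cite{Bo1} and for
$f(T^{an}x)g(T^{bn}x)$ \cite{Bo2}. Krause, Mirek and Tao \cite{KMT} treated
$f(T^nx)g(T^{P(n)}x)$ with $\deg P\ge2$. Kosz, Mirek, Peluse, Wan and Wright
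\cite{KMPWW} then handled $\prod_jf_j(T_j^{P_j(n)}x)$ for polynomials of distinct
degrees, and bounded the variation along lacunary sequences. Their result has since been
carried over to the primes \cite{MWW}, and the preprint \cite{OAI} treats the iterates
$n,2n,\dots,kn$ of a mixing transformation. For $k\ge2$ and arbitrary systems we know of
no nonlinear case of \eqref{FBL} that does not reduce to \cite{Bo1} or \cite{KMPWW}.

\subsection{Statement of the main result}
Let $S$ be a finite set and let $P_a\in\Z[n_1,\dots,n_m]$, $a\in S$, have degrees
$d_a\ge1$. The \emph{leading form} $P_a^\circ$ is the homogeneous part of $P_a$ of
degree $d_a$. We assume throughout that
\begin{equation}\label{indep}
\text{the forms }P_a^\circ,\ a\in S,\text{ are linearly independent.}
\end{equation}
For $m=1$ this says that the degrees are distinct. Let $T_a$, $a\in S$, be commuting
invertible measure-preserving transformations, not necessarily distinct, of a
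$\sigma$-finite space $(X,\mu)$. Given a partition $S=S_0\sqcup\dots\sqcup S_k$, with
empty blocks allowed, set
\[
U_j(n)=\prod_{a\in S_j}T_a^{P_a(n)},\qquad
A_Nf(x)=\E_{n\in[N]^m}\prod_{j\in[k]}f_j\big(U_0(n)U_j(n)x\big),
\]
where $f=(f_1,\dots,f_k)$. The norm $\V^r$ is defined in Section~\ref{sec:not}.

\begin{theorem}\label{main}
Assume \eqref{indep}. Let $1<p_1,\dots,p_k<\infty$ and $\frac1p=\sum_j\frac1{p_j}$.
Suppose that $p>1$, or that $p=1$ and $S_0=\emptyset$. Then the following hold for all
$f_j\in L^{p_j}(X)$.
\begin{itemize}
\item[(i)] (Mean ergodic theorem) $A_Nf$ converges in $L^p(X)$.
\item[(ii)] (Pointwise ergodic theorem) $A_Nf$ converges almost everywhere.
\item[(iii)] (Maximal ergodic theorem)
$\|\sup_N|A_Nf|\|_p\lesssim\prod_j\|f_j\|_{p_j}$.
\item[(iv)] (Variational ergodic theorem) If $S_0=\emptyset$ and $r>2$, then
\[
\|\V^r(A_Nf:N\in\Z_+)\|_p\lesssim\prod_j\|f_j\|_{p_j}.
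\]
\end{itemize}
\end{theorem}

The following remarks explain the scope of the theorem.
\begin{enumerate}
\item[1.] Taking $m=1$, $S_0=\emptyset$ and singletons $S_1,\dots,S_k$ gives the main
theorem of \cite{KMPWW}, with the same exponents. Even then (iv) is stronger, since $N$
is not restricted to a lacunary set. This strengthening is anticipated, but not proved,
in \cite[Section~7]{KMPWW}.

\item[2.] Let $D_j$ be the set of degrees of the nonconstant linear combinations of
$P_{1,j},\dots,P_{D,j}$. \emph{If $D_1,\dots,D_k$ are pairwise disjoint, then
\eqref{FBL} converges almost everywhere.} Indeed, modulo constants, the group generated
by $P_{1,j},\dots,P_{D,j}$ has a basis with distinct degrees, which we use as the block
$S_j$. An example is $f(T_1^nT_2^{n^3}x)\,g(T_3^{n^2}T_4^{n^4}x)$.

\item[3.] The block $S_0$ gives cases of Bergelson's question with equal degrees, such as
\[
f(T^{n^2}x)\,g(T^{n^2+n}x)\qquad\text{and}\qquad\prod_{j\in[k]}f_j(T^{n^{k+1}+n^j}x).
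\]
More generally, the theorem covers $f(T^{P(n)}x)g(T^{Q(n)}x)$ unless $P$, $Q$ and $P-Q$
all have the same degree.

\item[4.] For $m\ge2$ the theorem applies to $\prod_jf_j(T_j^{P_j(n)}x)$ with any linearly
independent nonconstant homogeneous polynomials, for instance $n_1^2,\ n_1n_2,\ n_2^2$.

\item[5.] If $\mu(X)=1$, every $T_a$ is totally ergodic and at most one block is empty,
then the proof shows that the limit is $\prod_j\int f_j\,d\mu$.
\end{enumerate}

\subsection{The method}
We use the multilinear circle method of \cite{KMT,KMPWW}. From these papers we take the
passage from an inverse theorem to a Weyl inequality, the decomposition of the major
arcs, the Taylor expansion at high frequencies, and the use of the Rademacher--Menshov
and Khintchine inequalities at low frequencies. We add three ingredients.
\begin{enumerate}
\item[1.] \emph{An inverse theorem for vector polynomials, with polynomial bounds}
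(Theorem~\ref{inverse}). It rests on PET induction \cite{Be1}, concatenation
\cite{TZ,Ku,KKL} and degree lowering \cite{Pe,PP}. We lower the degree by splitting a
block in two, a step related to the seminorm smoothing of \cite{FK,Ku}. Over prime fields
and in one variable, a counterpart was recently proved by He and Shao \cite{HS}, under
linear independence alone.

\item[2.] \emph{A multilinear improving inequality} (Lemma~\ref{improve}), deduced from
the Hausdorff--Young and Loomis--Whitney inequalities.

\item[3.] \emph{Estimates for inputs that vary with the scale} (Lemmas~\ref{chain}
and~\ref{LP}). When $S_0\ne\emptyset$, a major arc projection acts on a product that
itself depends on $N$, and the linear theory does not apply to it.
\end{enumerate}

\subsection{Open problems}
We do not settle the case of arbitrary linearly independent polynomials, raised in
\cite{KMPWW}. For example, $f(T_1^{n^2}x)g(T_2^{n^2+n}x)$ is not covered for general
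commuting $T_1,T_2$. We also leave open whether (iv) holds when $S_0\neq\emptyset$.

\section{Notation and useful tools}\label{sec:not}

\subsection{Basic notation}
After translating the $f_j$ we may assume that $P_a(0)=0$. Put $d=\max_ad_a$. For
$S'\subseteq S$ let $P_{S'}=(P_a)_{a\in S'}$, with values in $\Z^{S'}\subseteq\Z^S$, and
write $P=P_S$ and $Q_j=P_{S_j}$. Constants may depend on the polynomials and on the
exponents in use, but not on scales or functions. The letters $c$ and $C$ denote small
and large positive constants. An estimate involving $\eps$ holds for every $\eps>0$, with
an implied constant depending on $\eps$. The scales $L,M,M_0$ are powers of two. A
\emph{box} is a product of intervals. We write $e(t)=e^{2\pi it}$, and $\|t\|$ for the
distance from $t$ to $\Z$. For a sequence $(z_i)$ let
\[
V^r(z_i)=\sup_{i_0<\dots<i_J}\Big(\sum_\nu|z_{i_\nu}-z_{i_{\nu-1}}|^r\Big)^{1/r},\qquad
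\V^r(z_i)=\sup_i|z_i|+V^r(z_i).
\]

If $\fm(\xi)=\sum_yK(y)e(\xi\cdot y)$ has kernel $K\in\ell^1(\Z^{S'})$, we set
$\fm(D)f(x)=\sum_yK(y)f(x+y)$. Euclidean multipliers are denoted in the same way. Let
\[
L\circ\xi=(L^{d_a}\xi_a)_a,\qquad
w_L^{S'}(y)=\prod_{a\in S'}L^{-d_a}(1+L^{-2d_a}y_a^2)^{-1},\qquad
\cM_jf=\sup_Lw_L^{S_j}*|f|.
\]
The operator $\cM_j$ is bounded on $\ell^q$ for $q>1$, and $\cM_jf=|f|$ if
$S_j=\emptyset$.

By Calder\'on's principle \cite{Ca}, norm, maximal and variational estimates on $\Z^S$,
for summable kernels and exponents in H\"older's relation, transfer to every
measure-preserving $\Z^S$-action. We therefore prove them for the shifts of $\Z^S$ and
for $f_j\in\ell^1$.

\subsection{Heights and exponential sums}
The \emph{height} $\hgt_L(\xi)$ of $\xi\in\T^{S'}$ is the least $R\ge1$ for which some
positive integer $q\le R$ satisfies $\|q\xi_a\|\le RL^{-d_a}$ for all $a\in S'$. It is at
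most $L^d$, and deleting coordinates does not increase it.

\begin{lemma}\label{weylsum}
Under \eqref{indep}, for every box $I\subseteq[-L,L]^m$ and every $\xi\in\T^S$,
\[
\Big|L^{-m}\sum_{n\in I}e(\xi\cdot P(n))\Big|\lesssim\hgt_L(\xi)^{-c}.
\]
\end{lemma}

\begin{proof}
Let $\delta>0$ be the left-hand side. The multidimensional Weyl inequality (see
\cite{GT}) gives $q\lesssim\delta^{-C}$ such that each nonconstant coefficient
$\alpha_\gamma$ of $\xi\cdot P$ satisfies
$\|q\alpha_\gamma\|\lesssim\delta^{-C}L^{-|\gamma|}$. By \eqref{indep}, a fixed nonzero
multiple of $\xi_a$ is an integer combination of the $\alpha_\gamma$ with $|\gamma|=d_a$
and the $\xi_b$ with $d_b>d_a$. Downward induction on $d_a$ gives
$\hgt_L(\xi)\lesssim\delta^{-O(1)}$.
\end{proof}

Fix a large integer $C_0$ and let $G=\prod_{a\in S}\Z/C_0L^{d_a}\Z$, with its probability
measure. Let $G_{S'}$ be the coordinate subgroups, and identify their duals with subsets
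$\widehat G_{S'}\subseteq\T^{S'}$. Clearly
\begin{equation}\label{count}
\#\{\xi\in\widehat G_{S'}:\hgt_L(\xi)\le R\}\lesssim R^C,\qquad\text{so}\qquad
\sum_{\xi\in\widehat G_{S'}}\hgt_L(\xi)^{-C-1}\lesssim1.
\end{equation}
For $\theta\in\widehat G_{S'}$ let
$\Pj_\theta f(x)=\E_{y\in G_{S'}}f(x+y)e(-\theta\cdot y)$. This is the orthogonal
projection onto the functions with $f(x+y)=e(\theta\cdot y)f(x)$ for all $y\in G_{S'}$.

\subsection{Ionescu--Wainger projections}
We use the following form of the theorem of Ionescu and Wainger \cite{IW}. It is proved
in \cite[Section~3]{KMPWW}; see also \cite{KMSZ}. For bounded $R$ it follows from the
sampling principle of \cite{MSW}.

\begin{theorem}\label{IW}
Let $q_0\in2\Z_+$, $q_0'\le q\le q_0$, $\rho>2$ and $R\in\Z_+$. For $i\in\N$ let $\fm_i$
be a multiplier on $\R^{S'}$ supported where
$|\xi|_\infty\le\min\{(2q_0R^{q_0})^{-1},2^{-i}\}$. Put
$\fm_i^R=\sum_\theta\fm_i(\cdot-\theta)$, summed over the rational $\theta\in\T^{S'}$
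with denominator at most $R$. Then
\[
\|\fm_0^R(D)\|_{\ell^q\to\ell^q}\lesssim R^\eps\|\fm_0(D)\|_{L^{q_0}\to L^{q_0}},\qquad
\|\V^\rho(\fm_i^R(D)f)\|_{\ell^q}\lesssim R^\eps(\mathbf A+\mathbf B)\|f\|_{\ell^q}.
\]
Here $\mathbf A$ is the norm of $f\mapsto\V^\rho(\fm_i(D)f)$ on $L^q$, and $\mathbf B$ is
the supremum over signs of the norm of $\sum_i\pm(\fm_{i+1}-\fm_i)(D)$ on $L^{q_0}$.
\end{theorem}

Let $\eta$ be a smooth even function on $\R^{S'}$ with
$\one_{|\xi|_\infty\le1/4}\le\eta\le\one_{|\xi|_\infty<1/2}$. Let $\Sigma_l^{S'}$ be the
set of rational points of $\T^{S'}$ with denominator in $(2^{l-1},2^l]$. Define
\begin{gather*}
\eta_L(\xi)=\eta_{L,0}(\xi)=\eta(L\circ\xi),\qquad
\eta_{L,s}=\eta_{2^{-s}L}-\eta_{2^{1-s}L}\quad(s\ge1),\\
\pi^{S'}_{L,l,s}=\sum_{\theta\in\Sigma_l^{S'}}\eta_{L,s}(\cdot-\theta),\qquad
\Pi^{S'}_{L,u}=\sum_{0\le l,s\le u}\pi^{S'}_{L,l,s}.
\end{gather*}
For $S'=\emptyset$ we have $\pi_{L,0,0}=1$ and all other $\pi_{L,l,s}$ vanish. We use
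these multipliers only when $l,s\le u$ and $L\ge2^{C_1(u+1)}$, where $C_1$ is large in
terms of the polynomials and the finitely many exponents $q\in(1,\infty)$ in use. Then
Theorem~\ref{IW} gives
\begin{equation}\label{IWb}
\|\pi_{L,l,s}(D)\|_{\ell^q\to\ell^q}\lesssim2^{\eps l},\qquad
\|\Pi_{L,u}(D)\|_{\ell^q\to\ell^q}\lesssim2^{\eps u}.
\end{equation}
Moreover,
\begin{equation}\label{supp}
\pi_{L,l,s}(\xi)\ne0\implies2^{\max\{l,s\}-3}\le\hgt_L(\xi)\le2^{l+ds},\qquad
\Pi_{L,u}=1\ \text{ on }\{\hgt_L\le2^{u-2}\}.
\end{equation}
For the lower bound, note that the fraction realizing $\hgt_L(\xi)$ equals the centre
$\theta$ of the arc containing $\xi$. Indeed, both have denominators $2^{O(u)}$ and lie
within $2^{O(u)}/L$ of $\xi$. The other assertions are immediate.

\section{The inverse theorem}

\subsection{Statement}
In this section $S=S_*\sqcup S_1\sqcup\dots\sqcup S_k$, where $k\ge0$ and
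$S_1,\dots,S_k$ are nonempty. Given $1$-bounded functions $g,f_1,\dots,f_k$ on $G$, a map
$\phi\colon G\to\T^{S_*}$ and a box $I\subseteq[L]^m$, put
\begin{equation}\label{form}
\Lambda=\E_{x\in G}\E_{n\in[L]^m}\one_I(n)\,g(x)\,e\big(\phi(x)\cdot P_{S_*}(n)\big)
\prod_{j\in[k]}f_j(x+Q_j(n)).
\end{equation}
Let $0<\delta\le1$. We call a quantity \emph{large} if its modulus is
$\gtrsim\delta^{O(1)}$, and a frequency \emph{major} if its height is
$\lesssim\delta^{-O(1)}$.

\begin{theorem}\label{inverse}
If $|\Lambda|\ge\delta$, then
\begin{itemize}
\item[(a)] $\E_x|g(x)|\one_{\phi(x)\text{ is major}}$ is large;
\item[(b)] for each $j\in[k]$ there is a major $\theta\in\widehat G_{S_j}$ such that
$\|\Pj_\theta f_j\|_2$ is large.
\end{itemize}
\end{theorem}

\subsection{Box norms and concatenation}
For $\bh=(h_1,\dots,h_s)$ write $\Sigma\bh=h_1+\dots+h_s$. A function of $\bh$ and other
variables is \emph{degenerate in $\bh$} if it is a product of $1$-bounded functions, each
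independent of some $h_i$. Let $\Delta_hf(x)=f(x+h)\overline{f(x)}$ and
$\Delta_\bh=\Delta_{h_1}\cdots\Delta_{h_s}$. For a list
$\bm\lambda=(\lambda_1,\dots,\lambda_s)$ of probability measures on $G$, with independent
$h_i,h_i'\sim\lambda_i$, define
\[
[f]_{\bm\lambda}=\sup_{B\text{ degenerate}}|\E_{x,\bh}f(x+\Sigma\bh)B(x,\bh)|,\qquad
\|f\|_{\bm\lambda}^{2^s}=\E_{x,\bh,\bh'}\Delta_{\bh-\bh'}f(x).
\]
A subgroup stands for its uniform measure, and $H^t$ for $t$ copies of $H$. We use the
following standard facts for $1$-bounded $f$.
\begin{itemize}
\item[(B1)] $[f]_{\bm\lambda}\le\|f\|_{\bm\lambda}\le[f]_{\bm\lambda}^{2^{-s}}$. The first
bound is the Cauchy--Schwarz inequality, and the second follows by fixing $\bh'$.
\item[(B2)] $[f]_{\bm\lambda}$ does not decrease if we append an entry or shrink a
subgroup. This follows by translating $x$.
\item[(B3)] If $s\ge2$ and $\lambda_1$ has density $w$ on a subgroup $H$, then
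$[f]_{\lambda_1,\dots}\le\tau[f]_{H,\dots}+\tau^{-1}\|w\|_{L^2(H)}^2$ for $\tau>0$. To
see this, absorb $\tau^{-1}w\one_{w\le\tau}$ into $B$.
\item[(B4)] If the $h_i$ are functions of independent random variables $\omega_i$, we may
allow $B$ to be degenerate in $(\omega_1,\dots,\omega_s)$. Indeed, write each $\omega_i$
as a function of $h_i$ and an independent seed, and fix the seeds.
\item[(B5)] Suppose that largeness of $\E_i[f]_{\bm\lambda_i}$ implies largeness of
$[f]_{\bm\mu}$ for every $1$-bounded $f$. Then the implication persists when one list of
bounded length is appended to both sides. This follows from (B1), on applying the
implication to the derivatives of $f$ along that list.
\end{itemize}

The next lemma is a form of the concatenation results in \cite{Ku,KKL}. We prove the
version that we need.

\begin{lemma}\label{concat}
Let $H\le H_1,\dots,H_s\le G$, and let $\lambda_{j,i}$ be probability measures on $H_j$,
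with $i$ in a finite set. Suppose that
$\sum_{\xi\in\widehat H_j}(\E_i|\widehat\lambda_{j,i}(\xi)|^2)^\ell\lesssim1$ for all
$j$, where $\ell=O(1)$ is a power of two. If $f$ is $1$-bounded and
$\E_i[f]_{\lambda_{1,i},\dots,\lambda_{s,i}}$ is large, then $[f]_{H^t}$ is large for
some $t=O_{s,\ell}(1)$.
\end{lemma}

\begin{proof}
\step{Step 1} For lists $\bm\mu_i$ of a common length and measures $\lambda_i$, we claim
that
\begin{equation}\label{double}
\big(\E_i[f]_{\bm\mu_i,\lambda_i}\big)^4\le
\E_{i,i'}[f]_{\bm\mu_i,\bm\mu_{i'},\lambda_i*\lambda_{i'}}.
\end{equation}
Let $\bh\sim\bm\mu_i$ and $y\sim\lambda_i$. There is $B_i(x,\bh,y)$, degenerate in $\bh$,
such that $g_i(x,\bh)=\E_yf(x+\Sigma\bh+y)B_i(x,\bh,y)$ satisfies
\[
[f]_{\bm\mu_i,\lambda_i}^2\le\E|g_i|^2=\E_zf(z)D_i(z),\qquad
D_i(z)=\E_{\bh,y}(B_i\overline{g_i})(z-\Sigma\bh-y,\bh,y).
\]
So the left-hand side of \eqref{double} is at most $\E_{i,i'}\E_z\overline{D_i}D_{i'}$.
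Denote the variables in $D_{i'}$ by $\bh',y'$, substitute
$z=x+\Sigma\bh+y+\Sigma\bh'+y'$, and expand $g_i$ with a new variable $y''\sim\lambda_i$.
We obtain the average of
\[
f(x+\Sigma\bh+\Sigma\bh'+y'+y'')\,\overline{g_{i'}(x+\Sigma\bh+y,\bh')}
\]
times a function degenerate in $(\bh,\bh')$. The factor $g_{i'}$ is independent of
$(y',y'')$. Fixing $y$ and using (B4) gives \eqref{double}.

\step{Step 2} Let $\bm\mu_i=(\lambda_{j,i})_{j<s}$. Iterating \eqref{double} and using
(B2), we find that $\E_{i_1,\dots,i_\ell}[f]_{\bm\mu_{i_1},\dots,\bm\mu_{i_\ell},\nu,H}$
is large, where $\nu=\lambda_{s,i_1}*\dots*\lambda_{s,i_\ell}$. By Plancherel's theorem
the density $w$ of $\nu$ on $H_s$ satisfies $\E\|w\|_2^2\lesssim1$. By (B3) and (B2) we
may replace $\nu$ by $H$. This finishes the case $s=1$. For $s>1$, use induction on $s$
and (B5) to replace $\bm\mu_{i_1},\dots,\bm\mu_{i_\ell}$, one at a time, by copies
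of $H$.
\end{proof}

\subsection{Gowers norm control}

\begin{proposition}\label{PET}
Suppose that $a\in S_1$ has the largest degree in $S\setminus S_*$, and let
$H=G_{\{a\}}$. If $|\Lambda|\ge\delta$, then $[f_1]_{H^t}$ is large for some $t=O(1)$.
\end{proposition}

\begin{proof}
\step{Step 1} We consider finite sets $\mathcal R\ni0$ of vector polynomials $R(n;\bh)$
such that
\begin{equation}\label{state}
\E_\bh\Big|\E_x\E_{n\in[L]^m}\one_{I_\bh}(n)f_1(x)
\prod_{R\in\mathcal R\setminus\{0\}}f_{R,\bh}(x+R(n;\bh))\Big|
\end{equation}
is large. Here $\bh$ is a tuple of integer parameters in $(-L,L)^m$, the $I_\bh$ are
boxes, and the $f_{R,\bh}$ are $1$-bounded. Terms of $R$ independent of $n$ are absorbed
into $f_{R,\bh}$. Degrees refer to $n$, with $\bh$ treated as indeterminates. One member
$R_*$ of maximal degree is the \emph{base}. Its factor may also carry a phase
$e(\wp(y;n))$, where $y=x+R_*$ and $\wp(y;\cdot)$ is a polynomial of degree at most $d$.
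We maintain the condition
\begin{equation}\label{inv}
\deg R=\deg R_a\ge1\qquad\text{for all }R\in\mathcal R\setminus\{0\},
\end{equation}
where $R_a$ is the $a$-th coordinate. At the start $\mathcal R$ consists of $R_*=-Q_1$
and the $Q_j-Q_1$.

Suppose that $b=\deg R_*\ge2$. Apply the Cauchy--Schwarz inequality in $y$ and write the
second copy of $n$ as $n+h$. Each $R\ne R_*$ gives rise to $R$ and to
\[
R'(n)=R(n+h)-R_*(n+h)+R_*(n),
\]
and the degree of the phase drops. We have $\deg R'\le\max\{\deg R,b-1\}$. If
$\deg R\ge b-1$, setting $h=0$ shows that $\deg R'_a\ge\deg R$. Otherwise, and in
particular if $R=0$, we have $\deg R_a'=b-1$. So $R'\neq0$ and \eqref{inv} persists.
After $d+1$ such operations no factor remains at $R_*$, and we delete it.

Among the remaining $R$ that minimize $\deg(R-R_*)$, choose one of largest degree as the
new base. If the minimum is less than $b$, this choice has degree $b$. Otherwise all
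members compete. In both cases the new base has maximal degree.

Count the distinct leading forms of each degree among the nonzero $R-R_*$. Since
$R'-R_*$ is a translate of $R-R_*$, the Cauchy--Schwarz operations preserve these counts.
The change of base lowers the count in the minimal degree and preserves the higher ones.
The process therefore stops after $O(1)$ operations, with all members linear in $n$.

\step{Step 2} List the nonzero members as $R^1,\dots,R^s$, each repeated $d+1$ times. Let
$\tau$ be a small constant times a high power of $\delta$, and let
$n_i\in\{0,\dots,\lfloor\tau L\rfloor\}^m$. In \eqref{state}, replace $x$ by
$x-\sum_iR^i(n_i;\bh)$, and replace $n$ by $n+\sum_in_i$ everywhere except in
$\one_{I_\bh}$. The error is $O(\tau)$. The factor at $R^i$ no longer depends on $n_i$. A
phase remains only if $d_a=1$. In that case each of its monomials omits one of the $d+1$
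variables assigned to the base, so the phase is degenerate too. Average over the $n_i$,
fix $n$, and treat the restrictions $n_i\le\tau L$ as degenerate factors. By (B4),
$\E_\bh[f_1]_{\lambda_{1,\bh},\dots,\lambda_{s,\bh}}$ is large, where $\lambda_{i,\bh}$
is the law of $-R^i(n;\bh)$ for uniform $n\in\{0,\dots,L\}^m$.

\step{Step 3} Fix $R=R^i$ and let $S'\ni a$ index its nonzero coordinates. Up to terms
independent of $n$, each $R_{a'}$ is an integer combination of translates of $P_{a'}$ by
sums of the parameters. By Taylor's formula it equals
$\sum_\alpha\kappa_{a',\alpha}\partial^\alpha P_{a'}$, where
$\partial^\alpha=\prod_\nu(h_\nu\cdot\nabla)^{\alpha_\nu}$ and the $\kappa_{a',\alpha}$
are rational. Different $\alpha$ give different multidegrees in $\bh$. Also,
$\partial^\alpha$ is injective on forms of any degree at least $|\alpha|$, as one sees by
setting $h_\nu=n$. Since $R$ is linear in $n$, it follows that
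\[
R_{a'}=\sum_{|\alpha|=d_{a'}-1}\kappa_{a',\alpha}\partial^\alpha P_{a'}^\circ .
\]
By the same two facts and \eqref{indep}, the $R_{a'}$ with $a'\in S'$ are linearly
independent forms of degrees $d_{a'}$ in $(n,\bh)$. Lemma~\ref{weylsum}, applied to the
forms $R_{a'}(n-n';\bh)$, gives
$\E_\bh|\widehat\lambda_{i,\bh}(\xi)|^2\lesssim\hgt_L(\xi)^{-c}$ on $\widehat G_{S'}$. By
\eqref{count}, Lemma~\ref{concat} applies with $H_i=G_{S'}$.
\end{proof}

\subsection{Degree lowering}

\begin{proof}[Proof of Theorem~\ref{inverse}]
We induct on $\#(S\setminus S_*)$ and, when this is fixed, downward on $k$. For $k=0$ the
theorem follows from Lemma~\ref{weylsum}. Let $k\ge1$, and relabel the blocks so that
Proposition~\ref{PET} applies. Set $K=G_{S_1\setminus\{a\}}$ if $\#S_1\ge2$, and $K=H$
otherwise.

\step{Step 1} Regard $\Lambda$ as a functional of $f_1$. Substituting $x-Q_1(n)$ for $x$,
we write $\Lambda(f_1)=\E_xf_1F$, where $F=\E_nF_n$ and $F_n$ is the product of the other
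factors. Since $\Lambda(\overline F)=\|F\|_2^2\ge\delta^2$, Proposition~\ref{PET} and
(B2) show that $\|F\|_{H^s,H,K}$ is large for some $s=O(1)$. In Steps 2 and 3 we prove
that
\begin{equation}\label{lower}
s\ge1\text{ and }\|F\|_{H^s,H,K}\text{ large}\implies\|F\|_{H^s,K}\text{ large}.
\end{equation}

For $\bh\in H^s$ let $Z_\bh=\Delta_\bh F$. This is $F(x+\Sigma\bh)$ times a degenerate
function, and $\E_\bh\|Z_\bh\|_{H,K}^4$ is large. We use the dual--difference interchange
of \cite{Pe,PP} in the following form. Suppose that $\E_{x,\bh}Z_\bh u_\bh$ is large for
some $1$-bounded $u_\bh$. Apply the Cauchy--Schwarz inequality in $h_1,\dots,h_s$, with
$(x,n)$ fixed. It shows that
\begin{equation}\label{inter}
\E_{\bh^0,\bh^1}\E_{x,n}\prod_{\omega\in\{0,1\}^s}
\mathcal C^{|\omega|}\big[F_n(x+\Sigma\bh^\omega)\,u_{\bh^\omega}(x)\big]
\end{equation}
is large, where $\bh^\omega=(h_i^{\omega_i})_i$ and $\mathcal C$ is complex conjugation.
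For fixed $\bh^0,\bh^1$, the inner average has the form \eqref{form}, with
$\square u=\prod_\omega\mathcal C^{|\omega|}u_{\bh^\omega}$ in place of $f_1$ and with
new $g,\phi,f_2,\dots,f_k$.

\step{Step 2} Let $\#S_1\ge2$. Since $H\cap K=\{0\}$, choosing the best base point in
each coset of $H+K$ gives $[Z]_{H,K}\le\sup|\E_xZuv|$. The supremum is over $1$-bounded
$H$-invariant $u$ and $K$-invariant $v$. Hence there are $1$-bounded $K$-invariant
$v_\bh$ such that, with
\[
u_\bh(x)=\overline{\E_{y\in H}(Z_\bh v_\bh)(x+y)},
\]
the quantity $\E Z_\bh u_\bh v_\bh=\E|u_\bh|^2$ is large. Apply \eqref{inter} to
$u_\bh v_\bh$. By invariance,
\[
(\square u\,\square v)(x+Q_1(n))
=\square u\big(x+P_{S_1\setminus\{a\}}(n)\big)\,\square v\big(x+P_{\{a\}}(n)\big).
\]
Thus $S_1$ has been split in two and the induction hypothesis applies. By (b),
\eqref{count} and the pigeonhole principle, there is one $\theta\in\widehat K$ for which
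$\E_{\bh^0,\bh^1,x}\square u\cdot\overline{\Pj_\theta\square u}$ is large.

The function $\Pj_\theta\square u$ is $e(\theta\cdot x)$ times an $(H+K)$-invariant
function. Fix $\bh^1$ suitably and write $\bh=\bh^0$. Then $\E u_\bh\overline{W_\bh}$ is
large, where $W_\bh$ is $H$-invariant and is the product of a $1$-bounded $K$-invariant
function and a degenerate one. The character counts as degenerate because $s\ge1$. By the
definition of $u_\bh$, the average $\E Z_\bh v_\bh W_\bh$ is large. Replacing $x$ by
$x+y$ with $y\in K$ bounds this average by $[F]_{H^s,K}$, which proves \eqref{lower}.

\step{Step 3} Let $S_1=\{a\}$. By Plancherel's theorem,
$\|Z\|_{H,H}^4\le\E_x\max_{\psi\in\widehat H}|\Pj_\psi Z(x)|^2$. Choose $H$-invariant
maximizers $\psi_\bh(x)$ for $Z_\bh$, and put
$u_\bh(x)=\overline{\Pj_{\psi_\bh(x)}Z_\bh(x)}$. Then $\E Z_\bh u_\bh=\E|u_\bh|^2$ is
large, and
\[
\square u(x+Q_1(n))=\square u(x)\,e(-\Psi(x)P_a(n)),\qquad
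\Psi=\sum_\omega(-1)^{|\omega|}\psi_{\bh^\omega}.
\]
Thus in \eqref{inter} the index $a$ has moved to $S_*$. By part (a) of the induction
hypothesis and \eqref{count}, $\E|\square u|\one_{\Psi=\theta}$ is large for one
$\theta\in\widehat H$. Fix $\bh^1$ suitably, write $\bh=\bh^0$, and let $\Omega$ be the
$H$-invariant set of $(x,\bh)$ where $\Psi=\theta$. Since $|\square u|\le|u_\bh|$, the
quantity $\E Z_\bh u_\bh\one_\Omega=\E|u_\bh|^2\one_\Omega$ is large. On $\Omega$ we have
$\psi_\bh=\sum_i\psi^{(i)}$, with $\psi^{(i)}$ independent of $h_i$. So
$u_\bh\one_\Omega$ is the $H$-invariant function $u_\bh e(\psi_\bh x_a)\one_\Omega$ times
the degenerate function $\prod_ie(-\psi^{(i)}x_a)$. As before, \eqref{lower} follows.

\step{Step 4} By iteration, $\|F\|_{H,K}$ is large. The constructions in Steps 2 and 3,
with $s=0$, now show that $\Lambda(uv)$, respectively $\Lambda(u)$, is large, with the
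original $g,\phi,f_2,\dots,f_k$. The induction hypothesis gives (a), and (b) for all
$j\ne1$.

It remains to prove (b) for $j=1$. If $k\ge2$, write $\Lambda=\E_xf_2F'$. The form stays
large when $f_2$ is replaced by $\overline{F'}$. By what we have just proved,
$\|\Pj_\theta\overline{F'}\|_2^2$ is large for some $\theta\in\widehat G_{S_2}$. This
number is the value of the form at $f_2=\Pj_\theta\overline{F'}$. For that function the
block $S_2$ moves to $S_*$, and the induction hypothesis gives (b) for $f_1$.

Let $k=1$. By (a), the points with $\hgt_L(\phi(x))>C\delta^{-C}$ contribute at most
$\delta/2$ to $\Lambda$, if $C$ is large enough. The other values of $\phi$ are covered
by $O(\delta^{-O(1)})$ boxes with sides $c\delta L^{-d_{a'}}$, $a'\in S_*$. Replacing
$\phi$ by a constant on each box costs at most $\delta/4$ in total. By the pigeonhole
principle, the Cauchy--Schwarz inequality and Plancherel's theorem,
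\[
\sum_{\theta\in\widehat G_{S_1}}
\big|\E_n\one_I(n)e((\phi_0,\theta)\cdot P(n))\big|^2\,\|\Pj_\theta f_1\|_2^2
\]
is large for some constant $\phi_0$. Lemma~\ref{weylsum} and \eqref{count} give (b).
\end{proof}

\section{Multilinear improving and Weyl inequalities}

In this section $S=S_*\sqcup S_0\sqcup\dots\sqcup S_k$, where $k\ge1$ and empty blocks
are allowed. We put $G'=G_{S\setminus S_*}$.

\begin{theorem}\label{weyl}
Let the exponents be as in Theorem~\ref{main}. Let $\phi\in\T^{S_*}$, let $g$ be
$1$-bounded on $\Z^S$, and let $\fm\in C^\infty(\T^{S_0})$ satisfy
$\|\fm(D)\|_{\ell^p\to\ell^p}\le1$. Put
\[
Z_n(x)=\fm(D)\Big[g\prod_{j\in[k]}f_j(\cdot+Q_j(n))\Big](x+Q_0(n)).
\]
Suppose that $\fm$, or the Fourier transform of some $f_j$ in the variables $S_j$,
vanishes on $\{\hgt_L<R\}$. Then, with the supremum over boxes $I\subseteq[L]^m$,
\[
\Big\|\sup_I\big|\E_{n\in[L]^m}\one_I(n)e(\phi\cdot P_{S_*}(n))Z_n\big|\Big\|_{\ell^p}
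\lesssim R^{-c}\prod_j\|f_j\|_{\ell^{p_j}}.
\]
\end{theorem}

\subsection{The improving inequality}

\begin{lemma}\label{improve}
Let $1<p_0,\dots,p_k<\infty$ and $\sum_{j=0}^k1/p_j=1$. There is
$\kappa\in(1,\min_jp_j)$ such that
\[
\E_{x\in G'}\E_{n\in[L]^m}\prod_{j=0}^k|f_j(x+Q_j(n))|
\lesssim\prod_{j=0}^k\|f_j\|_{L^{p_j/\kappa}(G')}.
\]
\end{lemma}

\begin{proof}
H\"older's inequality bounds the form whenever the reciprocals of the exponents sum to
$1$. By interpolation, it suffices to bound it for one tuple whose reciprocals sum to
more than $1$.

For $j\in[k]$ normalize $\|f_j\|_{2k}=1$. Let $u_j(x)=\E_n|f_j|^k(x+Q_j(n)-Q_0(n))$, and
let $v_j(x)$ be the normalized $L^2$ norm of $|f_j|^k$ on $x+G_{S_0\cup S_j}$. The form
is at most $\E_x|f_0|\prod_ju_j^{1/k}$. By Lemma~\ref{weylsum}, \eqref{count} and the
Hausdorff--Young inequality, there is $q\in(2,\infty)$ such that the $L^q$ norm of $u_j$
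on each such coset is $O(v_j)$. Thus $u_j=v_j^{1-2/q}r_j$ with
$\|r_j\|_q^q\lesssim\|v_j\|_2^2=1$.

The function $v_j$ does not depend on the variables $S_0\cup S_j$. The Loomis--Whitney
inequality therefore gives $\|\prod_jv_j\|_{2/(k-1)}\le1$; for $k=1$ we have
$v_1\equiv1$. By H\"older's inequality, $\|\prod_ju_j\|_\tau\lesssim1$, where
\[
\frac1\tau=\Big(1-\frac2q\Big)\frac{k-1}2+\frac kq=\frac{k-1}2+\frac1q<\frac k2.
\]
So the form is bounded for the exponents $((k\tau)',2k,\dots,2k)$, and $(k\tau)'<2$.
\end{proof}

\subsection{Proof of the multilinear Weyl inequality}

\begin{proof}[Proof of Theorem~\ref{weyl}]
\step{Step 1} First fix $I$. If $p>1$, let $J=\{0,\dots,k\}$ and $p_0=p'$, move $\fm(D)$
onto the dual function, and change the signs of the $P_a$ with $a\in S_0$. If $p=1$, let
$J=[k]$ and absorb the dual function into $g$. In both cases $\#J\ge2$ and
$\sum_{i\in J}1/p_i=1$, and we must show that
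\begin{equation}\label{dual}
\Big|\sum_{x\in\Z^S}g(x)\E_n\one_I(n)e(\phi\cdot P_{S_*}(n))
\prod_{i\in J}f_i(x+Q_i(n))\Big|\lesssim R^{-c}\prod_{i\in J}\|f_i\|_{p_i}
\end{equation}
when one $f_j$, $j\in J$, satisfies the vanishing hypothesis. Bounded $R$ is trivial. If
$R>L^d$, or if $R>1$ and $S_j=\emptyset$, then $f_j=0$. So, after replacing $R$ by
$R^{1/d}$, we may assume that $C\le R\le L$ and $S_j\neq\emptyset$. Let $\Lambda$ be the
form in \eqref{dual} with $\sum_{x\in\Z^S}$ replaced by $\E_{x\in G'}$.

\step{Step 2} There is $b<\infty$ with the following property. Suppose that $f_i$ is
$1$-bounded for $i\ne j$, that $\|f_j\|_{L^b(G')}\le1$, and that $\Pj_\theta f_j=0$ for
all $\theta\in\widehat G_{S_j}$ of height at most $R_1$. Then
$|\Lambda|\lesssim R_1^{-c}$.

To prove this, let $\delta=|\Lambda|>0$, and let $f_j'$ be the part of $f_j$ where
$|f_j|\le2/\delta$. Then $\|f_j-f_j'\|_1\le(\delta/2)^{b-1}$. Apply Theorem~\ref{inverse}
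to $\delta f_j'/2$, with the functions of empty blocks absorbed into $g$. It gives
$\theta$ with $\hgt_L(\theta)\le C\delta^{-C}$ and
$\|\Pj_\theta f_j'\|_1\ge\delta^C/C$, where $C$ is independent of $b\ge2$. For large $b$
this forces $\Pj_\theta f_j\ne0$. Hence $R_1\le C\delta^{-C}$.

\step{Step 3} Let $2^u$ be comparable to a sufficiently small power of $R$, and let
$\Pi=\Pi^{S_j}_{L,u}(D)$. The bounds \eqref{IWb} transfer to $G'$. Normalize
$\|f_i\|_{L^{p_i}(G')}=1$ and split each $f_i$ at the level $\tau\ge1$. The upper part
has $L^{p_i/\kappa}$ norm at most $\tau^{1-\kappa}$. By Lemma~\ref{improve}, Step 2 and
\eqref{supp}, the form with $(1-\Pi)f_j$ in place of $f_j$ is
$O(2^{\eps u}(\tau^{1-\kappa}+\tau^{k+1}2^{-cu}))$. Take $\tau$ to be a small power of
$2^u$, and expand $\Pi f_j$ using \eqref{count} and \eqref{supp}. For arbitrary functions
on $G'$ we obtain
\begin{equation}\label{torus}
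|\Lambda|\lesssim\Big(2^{-cu}\|f_j\|_{p_j}
+2^{Cu}\max_{\hgt_L(\theta)\le R^{1/3}}\|\Pj_\theta f_j\|_{p_j}\Big)
\prod_{i\ne j}\|f_i\|_{p_i}.
\end{equation}

\step{Step 4} Tile $\Z^S$ by boxes $\mathcal Q$ with sides $L^{d_a}$ for $a\notin S_*$ and
$1$ for $a\in S_*$. Let $\chi$ be a smooth cutoff at this scale, equal to $1$ on every
$\mathcal Q+Q_i([L]^m)$. As $C_0$ is large, we may take $\chi$ supported in a concentric
fundamental domain $\mathcal Q^*$ of $G'$. The part of \eqref{dual} with
$x\in\mathcal Q$ is $\#G'$ times the form $\Lambda$ of $g\one_{\mathcal Q}$ and the
$\chi f_i$.

Let $\varphi$ be the kernel on $\Z^{S_j}$ of $\eta(R^{-1/3}L\circ\xi)$. If
$\hgt_L(\theta)\le R^{1/3}$ and $\xi$ is in the support of this multiplier, then
$\hgt_L(\theta+\xi)<R$. Hence $f_j(x)e(-\theta\cdot x)(\chi*\varphi)(x)$ sums to zero
over each coset of $\Z^{S_j}$. The difference $\chi-\chi*\varphi$ is $O(R^{-1/3})$ times a
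rapidly decaying function adapted to $\mathcal Q$. Therefore
\[
|\Pj_\theta(\chi f_j)|\lesssim R^{-1/3}\,w_L^{S_j}*|f_j|\qquad\text{on }\mathcal Q^*.
\]
Insert this into \eqref{torus} and sum over $\mathcal Q$ by H\"older's inequality. This
proves \eqref{dual}.

\step{Step 5} For $\tau\ge1$ there are $O(\tau^{2m})$ boxes such that every $I$ differs
from one of them in $O(L^m/\tau)$ points. For $\kappa>1$, this difference contributes
$O(\tau^{-1/\kappa'}(\E_n|Z_n|^\kappa)^{1/\kappa})$. We have
$\|(\E_n|Z_n|^\kappa)^{1/\kappa}\|_p\lesssim\prod_j\|f_j\|_{p_j}$ for a suitable
$\kappa$. If $p>1$, take $\kappa=p$. If $p=1$, use Jensen's inequality on each
$\mathcal Q$, apply Lemma~\ref{improve} to the functions $|\chi f_i|^\kappa$, and sum.
Taking $\tau$ to be a small power of $R$ completes the proof.
\end{proof}

\section{Multilinear circle method: proof of Theorem~\ref{main}}

We return to the partition $S=S_0\sqcup\dots\sqcup S_k$ and write $y^j$ for the
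$S_j$-component of $y$. In each norm estimate the $f_j$ are normalized in $\ell^{p_j}$.
For a multiplier $\fm$ on $\T^S$ with kernel $K$, let
\[
\cT[\fm]f(x)=\sum_yK(y)\prod_{j\in[k]}f_j(x+y^0+y^j).
\]
Then $A_N=\cT[\fa_N]$ with $\fa_N(\xi)=\E_{n\in[N]^m}e(\xi\cdot P(n))$. For multipliers
$\fm_j$ on $\T^{S_j}$ we have
\[
\cT\big[\fm\cdot(\fm_0\otimes\dots\otimes\fm_k)\big]f
=\fm_0(D)\,\cT[\fm]\big(\fm_1(D)f_1,\dots,\fm_k(D)f_k\big).
\]

\subsection{Minor arc estimates}
Write $N\sim L$ if $L/2<N\le L$. Take $C_2$ large in terms of $C_1$. For
$\bm l,\bm s\in\N^{\{0,\dots,k\}}$ put $l=\max_jl_j$, $s=\max_js_j$, $u=\max\{l,s\}$ and
$\mathbb L_u=\{L:L\ge2^{C_2(u+1)}\}$. For $N\sim L$ define
\[
A_N^{\bm l,\bm s}=\cT\Big[\fa_N\bigotimes_j\pi^{S_j}_{L,l_j,s_j}\Big]
\quad\text{if }L\in\mathbb L_u,
\]
and $A_N^{\bm l,\bm s}=0$ otherwise. Let
$\mathcal E_N=A_N-\sum_{\bm l,\bm s}A_N^{\bm l,\bm s}$.

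If $L\in\mathbb L_0$, then $\mathcal E_N=\cT[\fa_N(1-\bigotimes_j\Pi^{S_j}_{L,u})]$ for
the largest $u$ with $L\in\mathbb L_u$. Telescoping this product and using
Theorem~\ref{weyl}, \eqref{IWb} and \eqref{supp}, we get
$\|\sup_{N\sim L}|\mathcal E_Nf|\|_p\lesssim L^{-c}$. Also
$\mathcal E_Nf=\E_{n\in[N]^m}Z_n$ with $\|Z_n\|_p\lesssim L^\eps$, so its $1$-variation
over $N\sim L$ has norm $O(L^\eps)$. Since $(V^2)^2\le2V^1\sup|\cdot|$, we conclude that
\begin{equation}\label{minor}
\sum_L\|\V^2(\mathcal E_Nf:N\sim L)\|_p\lesssim1
\end{equation}
for the exponents of Theorem~\ref{main}. The main estimate on the major arcs is the
following.

\begin{proposition}\label{major}
There is a finite list of tuples with $2\le p_j\le\infty$ and
$0<\frac1p=\sum_j\frac1{p_j}\le1$ such that, for each $\bm l,\bm s$, the estimate
\[
\big\|\sup_N|A_N^{\bm l,\bm s}f|\big\|_p\lesssim2^{-cu}
\]
holds for one of these tuples. If $S_0=\emptyset$, it holds for $p_j=\max\{k,2\}$.
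\end{proposition}

Unless stated otherwise we take $p_j=\max\{k,2\}$ if $S_0=\emptyset$, and $p_j=2k$ if
$S_0\neq\emptyset$. We shall prove the two bounds
\begin{equation}\label{two}
\big\|\sup_N|A_N^{\bm l,\bm s}f|\big\|_p\lesssim2^{Cl-cs}\quad(s>0),\qquad\qquad
\big\|\sup_N|A_N^{\bm l,\bm s}f|\big\|_p\lesssim2^{\eps u-cl}.
\end{equation}
The proposition follows from the first when $s$ exceeds a large multiple of $l$, and from
the second otherwise. From now on $\bm l,\bm s$ are fixed and $L\in\mathbb L_u$.

\subsection{Basic variational estimates}
For $t\in[0,1]^m$ and $\theta\in\T^{S_j}$ let
\[
\sigma^j_{\theta,L,t}(\xi)=e\big((\xi-\theta)\cdot Q_j(Lt)\big)\eta_{L,s_j}(\xi-\theta),
\qquad\pi^j_{L,t}=\sum_{\theta\in\Sigma^{S_j}_{l_j}}\sigma^j_{\theta,L,t}.
\]
For an array $z=(z_{L,t})$ and $\rho>2$ put
\[
|z|_{\rho,t}=\V^\rho(z_{L,0}:L\in\mathbb L_u)+\Big(\sum_L|z_{L,t}-z_{L,0}|^2\Big)^{1/2}.
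\]
Then $\V^\rho(z_{L,t}:L\in\mathbb L_u)\lesssim|z|_{\rho,t}$ and
$|zz'|_{\rho,t}\lesssim|z|_{\rho,t}|z'|_{\rho,t}$.

\begin{lemma}\label{linear}
Let $1<q<\infty$ and $\rho>2$. Uniformly in $t$,
\[
\big\||\pi^j_{L,t}(D)f|_{\rho,t}\big\|_q\lesssim2^{\eps u}\|f\|_q,
\]
and the same holds for each $\sigma^j_{\theta,L,t}$. The Euclidean maximal operator with
kernels $w^{S_j}_{2^{-s_j}L}(\cdot-Q_j(Lt))$ has norm $O(s_j+1)$ on $L^q$.
\end{lemma}

\begin{proof}
Work first on $\R^{S_j}$, with $|y|_*=\max_a|y_a|^{1/d_a}$. Let $K_L$ be the kernel of
$e(\xi\cdot Q_j(Lt))\eta_{L,s_j}$ if $s_j>0$, and of $(e(\xi\cdot Q_j(Lt))-1)\eta_L$ if
$s_j=0$. The sum over $L$ of the moduli of these multipliers is $O(1)$. Since
$|Q_j(Lt)|_*\lesssim L$,
\[
\int_{|x|_*\ge C|y|_*}|K_L(x-y)-K_L(x)|\,dx
\lesssim\min\{1,\ 2^{s_j}|y|_*/L,\ L/|y|_*\},
\]
and the right-hand side has sum $O(s_j+1)$. By Calder\'on--Zygmund theory
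\cite[Chapter~I]{St}, convolution with $\sum_L\pm K_L$ has norm $O(s_j+1)$ on every
$L^q$. The shifted weights obey the same kernel estimate and their maximal operator is
bounded on $L^\infty$, which gives the last assertion.

Theorem~\ref{IW} and Khintchine's inequality now bound the corresponding discrete square
functions. This leaves only $\V^\rho(\pi^j_{L,0}(D)f)$ with $s_j=0$. For it we use the
second part of Theorem~\ref{IW}. There $\mathbf B\lesssim1$ by the above, and
$\mathbf A\lesssim1$ by L\'epingle's inequality for smooth approximate identities
\cite{JSW}. For a single $\theta$, modulate and take $l_j=0$.
\end{proof}

The next lemma is a variant of the chaining arguments in \cite{Bo1,KMT}.

\begin{lemma}\label{chain}
Let $1\le p,p_j<\infty$, and let $B\colon\prod_jL^{p_j}(\Omega)\to L^p(\Omega)$ be
$k$-linear with norm at most $1$. Let $2<\rho\le3$ and $J\ge2$, and let $(F^j_i)_i$ be
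finite sequences with $\|\V^\rho(F^j_i)\|_{p_j}\le1$. Then
\[
\Big\|\max_{i_1,\dots,i_k}|B(F^1_{i_1},\dots,F^k_{i_k})|\Big\|_p
\lesssim_\rho J^{C(\rho-2)},
\]
with $C$ independent of $\rho$, in each of the following cases:
\begin{itemize}
\item[(a)] the sequences have length at most $J$;
\item[(b)] $\Omega$ is a probability space and $B$ has norm at most $J$ into
$L^\infty(\Omega)$.
\end{itemize}
In case (a) with $p=2$, one may replace $|B|$ by $\cM B$, for any sublinear contraction
$\cM$ of $L^2$.
\end{lemma}

\begin{proof}
(a) Put $F_0^j=0$. Each $F^j_i$ is a sum of increments over dyadic intervals of indices,
at most one of each length. Fix one of the $O(\log^kJ)$ tuples of lengths, and bound the
maximum by the square function of $B(\Delta^1,\dots,\Delta^k)$ over all increments of
these lengths. If $p=2$, the operator $\cM$ can be removed at this point. Khintchine's
inequality, with $k$ independent families of signs, bounds the norm by
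\[
C\prod_j\Big\|\Big(\sum|\Delta^j|^2\Big)^{1/2}\Big\|_{p_j}\lesssim J^{k(1/2-1/\rho)}.
\]

(b) Fix $j$. Let $v=\V^\rho(F^j_i)$ and
$\omega_i=v^{-\rho}V^\rho(F^j_{i'}:i'\le i)^\rho$. For $i'<i$ we have
$|F^j_i-F^j_{i'}|\le v(\omega_i-\omega_{i'})^{1/\rho}$. The numbers
$\bar\omega_i=\int v^{p_j}\omega_i$ increase within $[0,1]$, and H\"older's inequality
gives
\[
\|F^j_i-F^j_{i'}\|_{p_j}^{p_j}\le(\bar\omega_i-\bar\omega_{i'})^{\min\{1,p_j/\rho\}}.
\]
So some subsequence of length $J^{O(1)}$ is $J^{-1}$-dense in $(F^j_i)_i$ for the
$L^{p_j}$ norm. Passing to these subsequences changes the maximum by $O(1)$ in
$L^\infty$. Now apply (a).
\end{proof}

\begin{lemma}\label{LP}
Let $\theta\in\T^{S_0}$, and let $\Phi_i$, $i\in\N$, have multiplier
$\eta_{2^i}(\cdot-\theta)$. For any finite sequence $(g_i)$ of functions on $\Z^S$,
\[
\sum_i\|(\Phi_i-\Phi_{i+1})g_i\|_4^4\lesssim\|\V^{5/2}(g_i)\|_4^4.
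\]
\end{lemma}

\begin{proof}
Let $v=\V^{5/2}(g_i)$ and $\lambda>0$. Set $z_i=0$ outside the range of indices. Inside
it, define $z_i=z_{i-1}$ at the points where $|g_i-z_{i-1}|\le\lambda$, and $z_i=g_i$
elsewhere. Then
\[
|g_i-z_i|\le\lambda,\qquad|z_i|\le v,\qquad
\sum_i|z_i-z_{i-1}|\lesssim\lambda^{-3/2}v^{5/2}\one_{v>\lambda}.
\]
The multiplier of $\Phi_i-\Phi_{i+1}$ takes values in $[0,1]$, and $\Phi_i$ is
self-adjoint. Hence
\begin{align*}
\sum_i\|(\Phi_i-\Phi_{i+1})z_i\|_2^2
&\le\sum_i\big(\langle\Phi_iz_i,z_i\rangle-\langle\Phi_iz_{i-1},z_{i-1}\rangle\big)\\
&\lesssim\sum_x\cM_0v\sum_i|z_i-z_{i-1}|
\lesssim\lambda^{-3/2}\sum_{x:\,v>\lambda}v^{5/2}\cM_0v.
\end{align*}
Since $|(\Phi_i-\Phi_{i+1})(g_i-z_i)|\lesssim\lambda$, Chebyshev's inequality gives
\[
\sum_i\#\{|(\Phi_i-\Phi_{i+1})g_i|>C\lambda\}
\lesssim\lambda^{-7/2}\sum_{x:\,v>\lambda}v^{5/2}\cM_0v.
\]
Integrating against $\lambda^3d\lambda$ gives the bound
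$C\sum_xv^3\cM_0v\lesssim\|v\|_4^4$.
\end{proof}

\subsection{Major arc estimates: the high frequency case}
We prove the first bound in \eqref{two}. The set $\Theta=\prod_j\Sigma_{l_j}^{S_j}$ has
$2^{O(l)}$ elements, so it suffices to bound the contribution of one $\theta\in\Theta$ by
$O(2^{-cs})$. Let $J=\{j:s_j>0\}$, $S_*=\bigcup_{j\notin J}S_j$ and $\beta=\xi-\theta$.
In $\fa_N(\xi)$ we expand
\[
e(\beta\cdot P_{S_*}(n))=\sum_{\gamma\in\N^{S_*}}\frac{(2\pi i)^{|\gamma|}}{\gamma!}
(L\circ\beta)^\gamma\,\big(L^{-1}\circ P_{S_*}(n)\big)^\gamma .
\]
Fix $\gamma$. Losses of size $C^{|\gamma|}$ are harmless, and we suppress them.

For $j\in J$ let $\Psi_L^j$ have multiplier $\eta_{L,s_j}(\beta^j)$. Interpolation between
$2$ and $\infty$ gives
\begin{equation}\label{sumL}
\sum_L\|\Psi_L^jf\|_q^q\lesssim\|f\|_q^q,\qquad 2\le q<\infty.
\end{equation}
For $j\notin J$ let $\Phi_L^j$ have multiplier $(L\circ\beta^j)^{\gamma^j}\eta_L(\beta^j)$.
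Then $|\Phi^j_Lf|\lesssim\cM_jf$. The proof of Lemma~\ref{linear} gives
$\|\V^{5/2}(\Phi_L^jf)\|_q\lesssim\|f\|_q$, through a square function if $\gamma^j\ne0$.
Put $g_L=\prod_{j\in[k]\setminus J}\Phi_L^jf_j$.

Summation by parts removes the weight $(L^{-1}\circ P_{S_*}(n))^\gamma$. It remains to
estimate $\sup_LY_L$, where
\[
Y_L=\sup_I\big|\E_{n\in[L]^m}\one_I(n)e(\theta\cdot P_{S_*}(n))Z_{L,n}\big|,\qquad
Z_{L,n}=\Gamma_{L,n}\Big[g_L\prod_{j\in J\setminus\{0\}}\Psi^j_Lf_j(\cdot+Q_j(n))\Big].
\]
Here $\Gamma_{L,n}=\Phi_L^0$ if $0\notin J$. If $0\in J$, it is $\Psi^0_L$ followed by
translation by $Q_0(n)$. By \eqref{supp}, the multiplier of some $\Psi_L^j$ vanishes on
$\{\hgt_L<2^{s-3}\}$.

\step{Case 1: $0\notin J$} This is the only case when $S_0=\emptyset$. Let $Y_L'$ be
$Y_L$ with $\Gamma_{L,n}$ and $g_L$ omitted. Then
\[
\sup_LY_L\lesssim\cM_0\Big[\sup_LY_L'\prod_{j\in[k]\setminus J}\cM_jf_j\Big].
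\]
Let $1/q=\sum_{j\in J}1/p_j$. Theorem~\ref{weyl}, H\"older's inequality in $L$ and
\eqref{sumL} give
\[
\sum_L\|Y_L'\|_q^q\lesssim2^{-csq}\sum_L\prod_{j\in J}\|\Psi_L^jf_j\|_{p_j}^q
\lesssim2^{-csq}.
\]
By H\"older's inequality, $\|\sup_LY_L\|_p\lesssim2^{-cs}$.

\step{Case 2: $0\in J$ and $\#J\ge2$} Take $p_j=2(\#J-1)$ for $j\in J\setminus\{0\}$, and
$p_j=\infty$ for $j\notin J$. Then $p=2$ and $g_L$ is bounded. Theorem~\ref{weyl} with
$g=g_L$ and $\fm(D)=\Psi^0_L$, followed by the same summation, gives
$\sum_L\|Y_L\|_2^2\lesssim2^{-2cs}$.

\step{Case 3: $J=\{0\}$} Take $p_j=4k$. We have $\Psi_L^0=\Psi_L^0\tilde\Psi_L$, where
$\tilde\Psi_L$ is the sum of $\Psi^0_L$ and the two adjacent differences
$\Phi_i-\Phi_{i+1}$ of Lemma~\ref{LP}. Apply Theorem~\ref{weyl} to the single function
$\tilde\Psi_Lg_L$, whose block is empty, and then apply Lemma~\ref{LP}. We get
\[
\sum_L\|Y_L\|_4^4\lesssim2^{-4cs}\sum_L\|\tilde\Psi_Lg_L\|_4^4
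\lesssim2^{-4cs}\|\V^{5/2}(g_L)\|_4^4\lesssim2^{-4cs},
\]
since the $\V^{5/2}$ norm is submultiplicative up to a constant.

\subsection{Major arc estimates: the low frequency case}
We prove the second bound in \eqref{two}.

\step{Step 1} Put
\[
H_{\theta,L,t}=\cT\Big[\bigotimes_j\sigma^j_{\theta^j,L,t}\Big]f,\qquad
W=\cM_0\Big[\prod_{j\in[k]}\cM_jf_j\Big].
\]
Then $\|W\|_p\lesssim1$, and
\[
A_N^{\bm l,\bm s}f=\sum_{\theta\in\Theta}\E_{n\in[N]^m}e(\theta\cdot P(n))H_{\theta,L,n/L}.
\]
The kernel of $\bigotimes_j\sigma^j_{\theta^j,L,t}$ and its $t$-gradient are
$O(2^{Cu}w_L^S)$. So $H_{\theta,L,t}$ and its $t$-gradient are $O(2^{Cu}W)$. The function
$e(\theta\cdot P(n))$ has period at most $2^{Cl}$; let $\mathfrak g(\theta)$ be its mean.
Summing over periods gives
\begin{equation}\label{approx}
A_N^{\bm l,\bm s}f=\avg_{t\in[0,N/L]^m}\sum_{\theta\in\Theta}
\mathfrak g(\theta)H_{\theta,L,t}+O(2^{Cu}L^{-1}W).
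\end{equation}

Let $M=2^{C_1(u+1)}$ and $c_\theta=\mathfrak g(\theta)-\fa_M(\theta)$, so that
$\sum_\theta|c_\theta|\lesssim2^{Cu}/M$. The kernel of
$(\fa_M-\fa_M(\theta))\bigotimes_j\sigma^j_{\theta^j,L,t}$ is
$O(2^{Cu}M^dL^{-1}w^S_L)$, by the mean value theorem. The constants $C$ here do not
depend on $C_1,C_2$. As $C_2$ is large,
\begin{equation}\label{model}
A_N^{\bm l,\bm s}f=\avg_{t\in[0,N/L]^m}
\Big(\mathcal A_{L,t}+\sum_\theta c_\theta H_{\theta,L,t}\Big)+O(L^{-3/4}W),
\end{equation}
where
\[
\mathcal A_{L,t}=\pi^0_{L,t}(D)A_M(F_{L,t}),\qquad
F_{L,t}=\big(\pi^j_{L,t}(D)f_j\big)_{j\in[k]}.
\]
As $C_1$ is large, the terms other than $\mathcal A_{L,t}$ are $O(2^{-u}W)$. It remains
to prove, uniformly in $t$, that
\begin{equation}\label{low}
\big\|\sup_L|\mathcal A_{L,t}|\big\|_p\lesssim2^{\eps u-cl}.
\end{equation}

\step{Step 2} For $M_0\ge M$ let
\[
B_{M_0}=\cT\Big[\fa_M\cdot\pi^{S_0}_{M_0,l_0,0}\otimes
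\bigotimes_{j\in[k]}\pi^{S_j}_{M,l_j,0}\Big].
\]
The factor with $l_j=l$ vanishes on $\{\hgt_M<2^{l-3}\}$. By Theorem~\ref{weyl} and
\eqref{IWb}, $B_{M_0}$ has norm $O(2^{-cl})$. We claim that, uniformly in $M_0$,
\begin{equation}\label{Bmax}
\big\|\sup_L|B_{M_0}(F_{L,t})|\big\|_p\lesssim2^{\eps u-cl}.
\end{equation}

The kernel of $B_{M_0}$ is $O(2^{Cl}w_{M_0}^{S_0}\otimes w_M^{S\setminus S_0})$. Restrict
it to the box where $|y_a|\le MM_0^{d_a}$ for $a\in S_0$ and $|y_a|\le M^{d_a+1}$ for
$a\notin S_0$. The discarded part has $\ell^1$ norm $O(2^{Cl}/M)=O(2^{-l})$. Its
contribution to \eqref{Bmax} is acceptable by Minkowski's and H\"older's inequalities and
Lemma~\ref{linear}.

Tile $\Z^S$ by boxes of this shape. On one tile, the truncated operator uses only the
values of its inputs on the tripled tile $\Omega$. With the probability measure on
$\Omega$, it has norm $O(2^{-cl})$ into $L^p$. Its norm into $L^\infty$ is $O(M^C)$,
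whatever the size of $M_0$: there are $O(M^C)$ choices of $(y^1,\dots,y^k)$, and for each
we apply H\"older's inequality to the average over $y^0$. Apply Lemma~\ref{chain}(b), sum
over the tiles, and use Lemma~\ref{linear}. This gives the bound
$O(2^{\eps u-cl}M^{C(\rho-2)})$. Taking $\rho$ close to $2$ proves \eqref{Bmax}.

If $S_0=\emptyset$, then $\mathcal A_{L,t}=B_M(F_{L,t})$, and \eqref{low} follows.

\step{Step 3} Let $S_0\ne\emptyset$, so that $p=2$. Put $\mathsf q=(2^{l_0})!$ and choose
$M_0\in[M\mathsf q,2M\mathsf q)$. There are $2^{O(u+1)}$ scales $L<2^{u+1}M_0$. For these
we write $\mathcal A_{L,t}=\pi^0_{L,t}(D)B_M(F_{L,t})$. We then apply
Lemma~\ref{chain}(a), with $\rho$ close to $2$ and with $\cM$ a multiple of
$\sup_L|\pi^0_{L,t}(D)\,\cdot\,|$. By Lemma~\ref{linear} this gives \eqref{low} for these
scales.

For $L\ge2^{u+1}M_0$, comparing supports gives
$\pi^0_{L,t}=\Phi_{L,t}\,\pi^{S_0}_{M_0,l_0,0}$, where
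$\Phi_{L,t}=\sum_{\mathsf q\theta=0}\sigma^0_{\theta,L,t}$. Hence
\[
|\mathcal A_{L,t}(x)|\lesssim\mathsf q^{\#S_0}\sum_{y\in\mathsf q\Z^{S_0}}
w^{S_0}_{2^{-s_0}L}(y-Q_0(Lt))\,\sup_{L'}|B_{M_0}(F_{L',t})|(x+y).
\]
The weights vary by a bounded factor on cubes of side $\mathsf q$. So on each coset of
$\mathsf q\Z^{S_0}$ we may use the Euclidean maximal bound of Lemma~\ref{linear}. With
\eqref{Bmax}, this proves \eqref{low}, and hence Proposition~\ref{major}.

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\step{Step 1} Let $S_0=\emptyset$ and $2<\rho<r$. For any array $z_{L,t}$, the $\V^1$
norm of $\avg_{t\in[0,N/L]^m}(z_{L,t}-z_{L,0})$ over $N\sim L$ is
$O(\int|z_{L,t}-z_{L,0}|\,dt)$. Therefore
\[
\V^\rho\Big(\avg_{t\in[0,N/L]^m}z_{L,t}:N\sim L\in\mathbb L_u\Big)
\lesssim\int_{[0,1]^m}|z|_{\rho,t}\,dt.
\]
Apply this to \eqref{model}, whose error term has $\ell^2$ norm $O(W)$ in $N$. Here
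$H_{\theta,L,t}$ is a product, and $\mathcal A_{L,t}$ is a fixed average of products, of
translates of the functions in Lemma~\ref{linear}. By Minkowski's and H\"older's
inequalities,
\begin{equation}\label{trivial}
\|\V^\rho(A_N^{\bm l,\bm s}f:N\in\Z_+)\|_p\lesssim2^{\eps u}
\end{equation}
for any prescribed $1<p_j<\infty$ with $p\ge1$.

Prolong the segment from $(1/\max\{k,2\})_j$ to the given $(1/p_j)_j$ slightly beyond the
latter point. The new endpoint still has $1<p_j<\infty$ and $p\ge1$. Choose $C_1,C_2$ for
these three tuples. Interpolating the linearized maximal operator between
Proposition~\ref{major} and \eqref{trivial} gives the decay $2^{-cu}$ at the given
exponents. Since $\V^r\lesssim(\V^\rho)^{\rho/r}(\sup|\cdot|)^{1-\rho/r}$, we get
$\|\V^r(A_N^{\bm l,\bm s}f)\|_p\lesssim2^{-cu}$. Summing over $\bm l,\bm s$, adding
\eqref{minor} and transferring to $X$ proves (iv). Parts (i)--(iii) follow from (iv).

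\step{Step 2} Let $S_0$ be arbitrary and $p>1$. We now work on $X$. By H\"older's
inequality,
\[
|A_Nf(x)|\le\prod_j\big(\E_{n\in[N]^m}|f_j|^{p_j/p}(U_0(n)U_j(n)x)\big)^{p/p_j}.
\]
The maximal function of the linear averages along any integer polynomial mapping is
bounded on $L^p$ \cite{Bo1,MST}. This gives (iii). It then suffices to prove (ii) for
$f_j\in L^1\cap L^\infty$, and (i) follows by dominated convergence.

By \eqref{minor} and Proposition~\ref{major}, transferred to $X$, we have
$\mathcal E_Nf\to0$ and $\sum_{\bm l,\bm s}\sup_N|A_N^{\bm l,\bm s}f|<\infty$ almost
everywhere. By \eqref{approx}, which also holds on $X$, it remains to show that each
$H_{\theta,L,t}$ converges almost everywhere as $L\to\infty$, uniformly in $t$, to a limit
independent of $t$.

Let $K^j_{L,t}=\sigma^j_{\theta^j,L,t}(D)$. Let $\Pj_{\theta^j}$ be the projection onto
the functions $g\in L^2(X)$ with $g\circ T_a=e(\theta_a)g$ for all $a\in S_j$. On such
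functions $K^j_{L,t}$ is multiplication by $\one_{s_j=0}$. For $g\in L^2\cap L^\infty$
and $a\in S_j$, it sends $g\circ T_a-e(\theta_a)g$ to a function that is uniformly
$O_u(\|g\|_\infty/L)$. These two classes span a dense subspace of $L^2$, and
$|K^j_{L,t}g|\lesssim_u\cM_jg$. Hence, for every $g\in L^2$,
\[
K^j_{L,t}g\to\one_{s_j=0}\Pj_{\theta^j}g
\quad\text{almost everywhere, uniformly in }t.
\]

So $g_{L,t}=\prod_{j\in[k]}K^j_{L,t}f_j$ converges in the same sense to some $g_\infty$.
The functions $\Delta_{L'}=\sup_{L\ge L',\,t}|g_{L,t}-g_\infty|$ decrease to zero and are
dominated by a multiple of $\cM_1f_1\in L^2$. Thus $\cM_0\Delta_{L'}$ decreases to zero
almost everywhere. It follows that
\[
H_{\theta,L,t}=K^0_{L,t}g_{L,t}\longrightarrow
\one_{\bm s=0}\,\Pj_{\theta^0}\prod_{j\in[k]}\Pj_{\theta^j}f_j
\]
almost everywhere, uniformly in $t$. This proves (ii). For totally ergodic $T_a$ only
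$\theta=0$ contributes, which gives the fifth remark after the theorem.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be1} V.~Bergelson, \emph{Weakly mixing PET}, Ergodic Theory Dynam. Systems 7
(1987).
\bibitem{Be2} V.~Bergelson, \emph{Ergodic Ramsey theory---an update}, London Math. Soc.
Lecture Note Ser. 228 (1996).
\bibitem{BL} V.~Bergelson, A.~Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147
(2002).
\bibitem{Bo1} J.~Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ.
Math. IH\'ES 69 (1989).
\bibitem{Bo2} J.~Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine
Angew. Math. 404 (1990).
\bibitem{Ca} A.~P.~Calder\'on, \emph{Ergodic theory and translation-invariant operators},
Proc. Nat. Acad. Sci. USA 59 (1968).
\bibitem{FK} N.~Frantzikinakis, B.~Kuca, \emph{Joint ergodicity for commuting
transformations and applications to polynomial sequences}, Invent. Math. 239 (2025).
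\bibitem{GT} B.~Green, T.~Tao, \emph{The quantitative behaviour of polynomial orbits on
nilmanifolds}, Ann. of Math. 175 (2012); erratum, 179 (2014).
\bibitem{HS} D.~He, X.~Shao, \emph{On the multidimensional polynomial Szemer\'edi
theorem}, arXiv:2611.17136.
\bibitem{IW} A.~Ionescu, S.~Wainger, \emph{$L^p$ boundedness of discrete singular Radon
transforms}, J. Amer. Math. Soc. 19 (2006).
\bibitem{JSW} R.~Jones, A.~Seeger, J.~Wright, \emph{Strong variational and jump
inequalities in harmonic analysis}, Trans. Amer. Math. Soc. 360 (2008).
\bibitem{KMPWW} D.~Kosz, M.~Mirek, S.~Peluse, R.~Wan, J.~Wright, \emph{The multilinear
circle method and a question of Bergelson}, Ann. of Math., to appear; arXiv:2411.09478.
\bibitem{KMSZ} D.~Kosz, M.~Mirek, W.~S{\l}omian, J.~Zhang, \emph{Remarks on the
Ionescu--Wainger multiplier theorem}, arXiv:2606.12663.
\bibitem{KMT} B.~Krause, M.~Mirek, T.~Tao, \emph{Pointwise ergodic theorems for
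non-conventional bilinear polynomial averages}, Ann. of Math. 195 (2022).
\bibitem{KKL} N.~Kravitz, B.~Kuca, J.~Leng, \emph{Quantitative concatenation for
polynomial box norms}, arXiv:2407.08636.
\bibitem{Ku} B.~Kuca, \emph{Multidimensional polynomial patterns over finite fields:
bounds, counting estimates and Gowers norm control}, Adv. Math. 448 (2024).
\bibitem{MSW} A.~Magyar, E.~M.~Stein, S.~Wainger, \emph{Discrete analogues in harmonic
analysis: spherical averages}, Ann. of Math. 155 (2002).
\bibitem{MST} M.~Mirek, E.~M.~Stein, B.~Trojan, \emph{$\ell^p(\Z^d)$-estimates for
discrete operators of Radon type: variational estimates}, Invent. Math. 209 (2017).
\bibitem{MWW} M.~Mirek, R.~Wan, J.~Wright, \emph{Pointwise convergence of polynomial
multiple ergodic averages along the primes}, arXiv:2505.15549.
\bibitem{OAI} OpenAI, \emph{Pointwise multiple ergodic averages for mixing
transformations}, preprint (2026), github.com/openai/math.
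\bibitem{Pe} S.~Peluse, \emph{Bounds for sets without polynomial progressions}, Forum
Math. Pi 8 (2020).
\bibitem{PP} S.~Peluse, S.~Prendiville, \emph{Quantitative bounds in the nonlinear Roth
theorem}, Invent. Math. 238 (2024).
\bibitem{St} E.~M.~Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.
\bibitem{TZ} T.~Tao, T.~Ziegler, \emph{Concatenation theorems for anti-Gowers-uniform
functions and Host--Kra characteristic factors}, Discrete Anal. (2016).
\bibitem{W} M.~Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of
Math. 175 (2012).
\end{thebibliography}

\end{document}
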